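# Higher uniform perfectness and the plus construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the uniform perfectness theorem for compactly supported diffeomorphisms to homology of every degree. For each $k$ we construct a closed $k$-manifold whose flat bundles represent all the spherical classes of degree $k$, in every group whose finitely generated subgroups can be displaced. The proof consists in showing that the plus construction commutes with arbitrary products of such groups. We then determine which sets of rational homology classes can be represented with a bounded number of simplices.

## Introduction.

Our purpose is to carry the uniform perfectness theorem for groups of diffeomorphisms from the first homology group to all the higher ones.

Let $G$ be the identity component of the group of compactly supported $C^\infty$ diffeomorphisms of $\mathbb R^q$, regarded as a discrete group. Thurston ([Th 2]) proved that $G$ is perfect. Burago, Ivanov and Polterovich ([B-I-P], see also [Ts]) showed that every $f\in G$ can even be written as
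$$
f=[a_1,b_1]\,[a_2,b_2]. \tag{1}
$$
Thus one fixed surface is enough to bound all the loops in $BG$. The bound rests on an algebraic property of $G$: a finitely generated subgroup commutes with its conjugates by the first $m$ powers of a suitable element, for $m$ as large as we wish. We shall call groups with this property displaceable.

The higher homology of $G$ is large, and it is unknown in most degrees. By the theorem of Mather and Thurston ([Ma], [Th 2]) it is tied to the classifying space of foliations. Formula (1) leads to the following problem. Which classes in $H_k(G)$ can be represented with a number of simplices that depends only on $k$? For diffeomorphisms of the circle, the Milnor-Wood inequality ([Wo]) excludes such a bound already in degree two.

One kind of higher analogue of (1) is known. Under closely related displacement hypotheses, real bounded cohomology vanishes in all positive degrees ([Mo], [M-N], [C-F-L-M]). Hence every real class of positive degree has representatives of arbitrarily small $\ell^1$-norm. This gives no control of the number of simplices, and we shall see that this number can in fact be unbounded.

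In this paper we solve the problem for all displaceable groups. Let $BG^+$ be the plus construction, and call a class spherical if it lies in the image of
$$
\pi_k(BG^+)\longrightarrow H_k(BG^+;\mathbb Z)=H_k(G;\mathbb Z).
$$
We prove that there is a closed oriented manifold $M_k$, depending only on $k$, such that every spherical class of every displaceable group $G$ equals $\rho_*[M_k]$ for some $\rho:\pi_1(M_k)\to G$ (theorem 4.1). If $G$ is perfect, this covers all the classes of degrees two and three. With rational coefficients the answer is complete: a set of classes of degree $k$ needs only a bounded number of simplices if and only if the subcoalgebras generated by its individual elements have bounded dimension (theorem 5.2).

Both results come from the formula
$$
\pi_k\Big(B\big(\textstyle\prod_i G_i\big)^+\Big)\cong\prod_i\pi_k(BG_i^+), \tag{2}
$$
valid for any family of displaceable groups (theorem 3.1). For $k=1$ it expresses the existence of a bound like (1). For the stable general linear groups it follows from the product theorem in algebraic $K$-theory, due to Carlsson ([Ca]) and reproved by Kasprowski and Winges ([K-W]). Their proofs use the categorical constructions of $K$-theory. Ours combines the telescoping argument of [B-I-P] with the acyclic tower of Dror ([Dr]) and the method of acyclic models ([E-M]).

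We have not found the problem posed in print in this form. Our method gives no explicit value for the bounds, and it does not treat the full diffeomorphism group of a closed manifold.

Groups are discrete unless the contrary is stated, and $B\Gamma$ is the nerve of $\Gamma$. Chain complexes of simplicial sets are not normalized.

The paper is arranged as follows. In §1 we introduce displaceable groups and describe $\pi_k(BG^+)$ in terms of finitely generated subgroups. In §2 we define sums of families of classes with an unbounded number of terms. In §3 we prove (2). In §4 we construct the manifolds $M_k$. In §5 we treat arbitrary rational classes. In §6 we apply the results to foliations.

## §1 Displaceable groups.

In this section we collect the properties of $BG^+$ that we need. The homomorphisms used later are defined only on finitely generated subgroups, and these may contain no nontrivial perfect subgroup. We shall therefore extend $\pi_k(BG^+)$ to a functor on all groups that commutes with filtered colimits.

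(1.1) We start with the class of groups under study.

**Definition 1.1.** Let $H$ be a subgroup of $G$. An element $t\in G$ *displaces $H$ $m$ times* if the subgroups $t^jHt^{-j}$, $0\le j\le m$, commute for distinct values of $j$. The group $G$ is *displaceable* if such an element exists for every finitely generated $H$ and every $m$.

Let $N$ be a manifold and $0\le r\le\infty$. The group of compactly supported $C^r$ diffeomorphisms of $N\times\mathbb R$ is displaceable, and so is its identity component. One takes for $t$ the time one map of a large multiple of the unit field along $\mathbb R$, cut off far away. The same argument applies to compactly supported Hamiltonian diffeomorphisms of $\mathbb R^{2n}$. Shifting blocks shows that $GL_\infty(R)$, for any ring $R$, and the infinite symmetric and braid groups are displaceable.

Any product of displaceable groups is displaceable, since $t$ may be chosen factor by factor. Every finitely generated subgroup of a displaceable group lies in a countable displaceable subgroup, obtained by adjoining displacing elements repeatedly.

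**Lemma 1.2.** *Let $G$ be displaceable, with commutator subgroup $G'$. Then $G'$ is perfect. On a given finitely generated subgroup, conjugation by an element of $G$ agrees with conjugation by some element of $G'$.*

*Proof.* If $t$ displaces $\langle a,b\rangle$ twice, then
$$
[a,b]=[\,a\cdot ta^{-1}t^{-1},\ b\cdot t^2b^{-1}t^{-2}\,]\in[G',G'].
$$
If $t$ displaces $\langle H,g\rangle$ once, then $g$ and $g\cdot tg^{-1}t^{-1}$ induce the same map on $H$. ∎

(1.2) A map is acyclic if its homotopy fibres have the integral homology of a point. Acyclic maps are homology isomorphisms, and they are stable under homotopy base change and finite products.

If $\Gamma'$ is perfect, there is an acyclic map $B\Gamma\to B\Gamma^+$ inducing $\Gamma\to\Gamma/\Gamma'$ on fundamental groups. Every map from $B\Gamma$ that kills $\Gamma'$ factors through it, uniquely up to homotopy (see [H-H]). We take $B\Gamma^+$ to be a Kan complex containing $B\Gamma$.

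The next construction is that of [Dr]. Let $X$ be a pointed Kan complex and $k\ge1$. Let $L_kX$ be the simplicial abelian group obtained from $\mathbb Z[X]/\mathbb Z[*]$ by the canonical truncation that kills the homotopy above degree $k$. Thus
$$
\pi_jL_kX=\widetilde H_j(X)\ \text{ for } j\le k,\qquad \pi_jL_kX=0\ \text{ for } j>k.
$$
Let $D_kX$ be the pull-back of the path fibration of $L_kX$ along the natural map $X\to L_kX$. It is a pointed Kan complex. The functor $D_k$ commutes with filtered colimits and sends a point to a point.

**Definition 1.3.** For any group $\Gamma$ and $k\ge1$, we write
$$
Z_0(\Gamma)=B\Gamma,\qquad Z_k(\Gamma)=D_kZ_{k-1}(\Gamma),\qquad P_k(\Gamma)=H_k(Z_{k-1}(\Gamma);\mathbb Z).
$$

The functor $P_k$ commutes with filtered colimits and vanishes on the trivial group.

**Proposition 1.4.** *If $\Gamma'$ is perfect, then $\widetilde H_j(Z_{k-1}(\Gamma))=0$ for $j<k$, and there is a natural isomorphism $P_k(\Gamma)\cong\pi_k(B\Gamma^+)$.*

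*Proof.* Put $Y_0=B\Gamma^+$ and $Y_k=D_kY_{k-1}$. Since $\pi_1Y_0$ is abelian, the Hurewicz theorem shows inductively that $Y_k$ is the $k$-connected cover of $Y_0$.

Suppose that $Z_{k-1}(\Gamma)\to Y_{k-1}$ is acyclic, as it is for $k=1$. Then it induces a weak equivalence on $L_k$. Therefore $Z_k(\Gamma)\to Y_k$ is a homotopy base change of it, and is acyclic too. Hence $Z_{k-1}(\Gamma)$ has the homology of $Y_{k-1}$ for all $k$, and we apply the Hurewicz theorem to $Y_{k-1}$. Naturality holds because a map of nerves extends to the plus constructions. ∎

In particular, for displaceable groups the projections give
$$
P_k(G_1\times G_2)\cong P_k(G_1)\oplus P_k(G_2). \tag{3}
$$

**Proposition 1.5.** *If $G$ is displaceable, inner automorphisms act trivially on $P_k(G)$. Equivalently, $BG^+$ is a simple space.*

*Proof.* Conjugation by $g$ acts on $\pi_k(BG^+)$ through the image of $g$ in $\pi_1(BG^+)$. So it acts trivially when $g\in G'$. Any element of $P_k(G)$ comes from a finitely generated subgroup, and lemma 1.2 reduces the general case to this one. ∎

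(1.3) Let $\Delta,\iota_1,\iota_2:\Gamma\to\Gamma\times\Gamma$ be the diagonal and the two inclusions.

**Definition 1.6.** An element $u\in P_k(\Gamma)$ is *additive* if $\Delta_*u=\iota_{1*}u+\iota_{2*}u$.

Homomorphisms send additive elements to additive elements. Let $\alpha,\beta:\Gamma\to G$ be homomorphisms whose images commute. Their pointwise product is the composite of $\Delta$ with $(\gamma,\gamma')\mapsto\alpha(\gamma)\beta(\gamma')$. So, for $u$ additive,
$$
(\alpha\beta)_*u=\alpha_*u+\beta_*u. \tag{4}
$$

**Lemma 1.7.** *If $G$ is displaceable, every $x\in P_k(G)$ is the image of an additive element of $P_k(\Gamma)$, for some finitely generated $\Gamma\subset G$.*

*Proof.* By (3), $x$ is additive. The groups $\Gamma\times\Gamma$ form a directed family with union $G\times G$. Hence a lift of $x$ becomes additive when $\Gamma$ is enlarged. ∎

## §2 Sums of families of classes.

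In this section we add classes simultaneously in all the factors of an infinite product. The number of terms is finite in each factor, but it need not be bounded.

(2.1) Let us fix $k\ge1$ and a family $(G_i)_{i\in I}$ of displaceable groups. A *set over $I$* is a set $A$ with a map $a\mapsto i(a)$ to $I$. Its fibres will be denoted by $A_i$. We write
$$
G_A=\prod_{a\in A}G_{i(a)},\qquad P(A)=P_k(G_A).
$$
These are contravariant in $A$. For $B\subset A$ and $x\in P(A)$, we denote the restriction by $x|_B$.

Assume that all the $A_i$ are finite. Let $\Gamma\subset G_A$ be finitely generated, and let $\Gamma_a$ be its projection to the factor $a$.

**Definition 2.1.** A *placement* of $\Gamma$ is an element $g\in G_A$ such that $g_a\Gamma_ag_a^{-1}$ and $g_b\Gamma_bg_b^{-1}$ commute whenever $a\ne b$ and $i(a)=i(b)$. It determines a homomorphism
$$
\Phi_g:\Gamma\longrightarrow G_I,\qquad \Phi_g(\gamma)_i=\prod_{a\in A_i}g_a\gamma_ag_a^{-1}.
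$$

Placements exist. Indeed the $\Gamma_a$, $a\in A_i$, generate a finitely generated subgroup of $G_i$, and we may use the successive powers of an element displacing it.

**Proposition 2.2.** *If $u\in P_k(\Gamma)$ is additive, then $(\Phi_g)_*u\in P(I)$ does not depend on the placement $g$.*

*Proof.* Let $g$ and $g'$ be two placements. We shall describe homomorphisms $\Gamma\to G_I$ by their $i$-th components, omitting $i$ from the notation.

Number the fibre as $A_i=\{1,\dots,m\}$. Let $H$ be the subgroup generated by all the $\Gamma_a$, $g_a$ and $g'_a$ with $a\in A_i$. Choose $t$ displacing $H$ $m$ times. For $\gamma\in\Gamma$ put
$$
h_a=g_a\gamma_ag_a^{-1},\qquad h_{>b}=h_{b+1}\cdots h_m .
$$
Then $\Phi_g(\gamma)=h_{>0}$. Define two more homomorphisms by
$$
\Psi_g(\gamma)=\prod_{b=1}^m t^b\,h_b\,t^{-b},\qquad
\Theta(\gamma)=\prod_{b=1}^m t^b\,h_{>b}\,t^{-b}.
$$
The image of $\Theta$ commutes with that of $\Phi_g$ by the choice of $t$. It also commutes with that of $\Psi_g$, because in addition $g$ is a placement. Since $h_bh_{>b}=h_{>b-1}$ and $h_{>m}=1$, we have
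$$
\Psi_g\Theta=t\,(\Phi_g\Theta)\,t^{-1}.
$$
The elements $t$ form a single element of the displaceable group $G_I$. By proposition 1.5 and (4),
$$
(\Psi_g)_*u+\Theta_*u=(\Phi_g)_*u+\Theta_*u .
$$
Thus $(\Phi_g)_*u=(\Psi_g)_*u$, and the same holds for $g'$. Finally $\Psi_{g'}$ is the conjugate of $\Psi_g$ by the element with components $\prod_b t^bg'_bg_b^{-1}t^{-b}$. A second application of proposition 1.5 ends the proof. ∎

(2.2) Let $x\in P(A)$. By lemma 1.7, it comes from an additive $u\in P_k(\Gamma)$, with $\Gamma\subset G_A$ finitely generated.

**Definition 2.3.** The *sum* of $x$ is $s_A(x)=(\Phi_g)_*u\in P(I)$, where $g$ is any placement of $\Gamma$.

Two choices of $u$ become equal in a larger finitely generated subgroup, and a placement of that subgroup is a placement of the smaller ones. So $s_A(x)$ is well defined by proposition 2.2. Using one subgroup for two classes, we see that $s_A$ is a homomorphism.

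**Proposition 2.4.** *For sets over $I$ with finite fibres, the sums have the following properties.*

1. *$s_I$ is the identity.*
2. *If $\theta:A\to B$ is a bijection over $I$, then $s_A(\theta^*x)=s_B(x)$.*
3. *$s_{A\sqcup B}(x)=s_A(x|_A)+s_B(x|_B)$.*
4. *In $P_k(G_i)$ we have $s_A(x)|_i=\sum_{a\in A_i}x|_a$.*

*Proof.* For 1, use the placement $g=1$. For 2, transport a placement by $\theta$. This does not change the homomorphism $\Phi_g$, since its factors commute. For 3, split the product defining $\Phi_g$ into the factors from $A$ and those from $B$, and apply (4). Property 4 follows from (4) and proposition 1.5. ∎

## §3 The product theorem.

In this section we prove formula (2). In the first degree where a space has reduced homology, each simplex can be completed to a cycle. We shall make these completions naturally, so that the sums of §2 can be applied to simplices.

**Theorem 3.1.** *For any family $(G_i)_{i\in I}$ of displaceable groups, the map*
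$$
B\Big(\prod_iG_i\Big)^+\longrightarrow\prod_iBG_i^+
$$
*is a weak equivalence.*

*Proof.* Consider the following assertions, each made for all families of displaceable groups.

$(\mathrm A_k)$ The map $Z_k(\prod G_i)\to\prod Z_k(G_i)$ is a weak equivalence.

$(\mathrm B_k)$ The map $P_k(\prod G_i)\to\prod P_k(G_i)$ is an isomorphism.

By proposition 1.4, the theorem amounts to $(\mathrm B_k)$ for all $k\ge1$. The assertion $(\mathrm A_0)$ holds because nerves commute with products.

Assume $(\mathrm A_{k-1})$ and $(\mathrm B_k)$. For $G$ displaceable, $L_kZ_{k-1}(G)$ is an Eilenberg-MacLane space $K(P_k(G),k)$. Homotopy groups and homotopy fibres of Kan complexes commute with products, so $(\mathrm A_k)$ follows. It remains to deduce $(\mathrm B_k)$ from $(\mathrm A_{k-1})$.

(3.1) For any set $A$ over $I$, whose fibres may now be infinite, put
$$
W_A=\prod_{a\in A}Z_{k-1}(G_{i(a)}).
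$$
Let $C_*(A)$ be its integral chain complex, augmented by $C_{-1}(A)=\mathbb Z$. By $(\mathrm A_{k-1})$ and proposition 1.4, we have, naturally in $A$,
$$
H_j(C_*(A))=0\ \text{ for } j<k,\qquad H_k(C_*(A))=P(A). \tag{5}
$$

**Lemma 3.2.** *There are homomorphisms $C_k(A)\to P(A)$, $c\mapsto\langle c\rangle$, natural in $A$, which send each cycle to its homology class.*

*Proof.* For $j\ge0$, let $U_j$ be the set over $I$ whose fibre at $i$ is the set of $j$-simplices of $Z_{k-1}(G_i)$. Let $U_{-1}=I$. Then $C_j(A)$ is the free abelian group on the maps $A\to U_j$ over $I$. By Yoneda's lemma, a natural homomorphism defined on $C_j$ can be prescribed freely on the generator $e_j\in C_j(U_j)$ given by the identity.

We construct natural maps $\eta_j:C_j\to C_{j+1}$, for $-1\le j\le k-1$, with
$$
\partial\eta_j+\eta_{j-1}\partial=\mathrm{Id},
$$
starting from $\eta_{-2}=0$. If $\eta_{j-1}$ is defined, then $e_j-\eta_{j-1}\partial e_j$ is a cycle. By (5) it is the boundary of a chain, which we take as $\eta_je_j$.

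For $c\in C_k(A)$, the chain $c-\eta_{k-1}\partial c$ is now a cycle. Let $\langle c\rangle$ be its class. ∎

(3.2) *Surjectivity.* Let $x_i\in P_k(G_i)$ be given for each $i$. Represent $x_i$ by a cycle of $Z_{k-1}(G_i)$,
$$
z_i=\sum_{a\in A_i^+}\sigma_a-\sum_{a\in A_i^-}\sigma_a,
$$
where the $\sigma_a$ are simplices, possibly repeated. We obtain two sets $A^\pm$ over $I$ with finite fibres, and a $k$-simplex $\sigma^\pm=(\sigma_a)$ of each $W_{A^\pm}$. Put
$$
x=s_{A^+}\langle\sigma^+\rangle-s_{A^-}\langle\sigma^-\rangle\in P(I).
$$
By property 4 of proposition 2.4 and the naturality in lemma 3.2, $x|_i=\langle z_i\rangle=x_i$.

(3.3) *Injectivity.* We first show that an identity between chains which holds in each factor gives an identity in $P(I)$.

**Lemma 3.3.** *Let $A^1,\dots,A^r$ be sets over $I$ with finite fibres, and let $c^l\in C_k(A^l)$. Assume that, for each $i$,*
$$
\sum_l\sum_{a\in A^l_i}c^l|_a=0
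$$
*as a chain of $Z_{k-1}(G_i)$. Then $\sum_l s_{A^l}\langle c^l\rangle=0$.*

*Proof.* Allowing repetitions among the $A^l$, we may assume that each $c^l$ is a simplex with sign $+1$ or $-1$. Let $A^+$ and $A^-$ be the disjoint unions of the $A^l$ of each sign. The simplices assemble into simplices $\sigma^\pm$ of $W_{A^\pm}$. By property 3, the sum in question is
$$
s_{A^+}\langle\sigma^+\rangle-s_{A^-}\langle\sigma^-\rangle .
$$
The hypothesis says that each simplex of $Z_{k-1}(G_i)$ occurs equally often in $\sigma^+|_{A^+_i}$ and in $\sigma^-|_{A^-_i}$. Hence there is a bijection $\theta:A^+\to A^-$ over $I$ with $\theta^*\sigma^-=\sigma^+$. The result follows from naturality and property 2. ∎

Now let $x\in P(I)$ satisfy $x|_i=0$ for all $i$, and represent it by a cycle $z\in C_k(I)$. For each $i$ there are $(k+1)$-simplices $\tau_b$ with
$$
z|_i=\sum_{b\in B^+_i}\partial\tau_b-\sum_{b\in B_i^-}\partial\tau_b .
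$$
They assemble into simplices $\tau^\pm$ of $W_{B^\pm}$. Lemma 3.3, applied to $z$, $-\partial\tau^+$ and $\partial\tau^-$, gives
$$
s_I\langle z\rangle=s_{B^+}\langle\partial\tau^+\rangle-s_{B^-}\langle\partial\tau^-\rangle .
$$
The left hand side is $x$, by property 1. The right hand side vanishes, because $\partial\tau^\pm$ are boundaries. This proves $(\mathrm B_k)$ and the theorem. ∎

## §4 Universal manifolds.

In this section we turn theorem 3.1 into bounds. Surjectivity bounds the size of cycles, and injectivity bounds the size of fillings.

(4.1) If $M$ is a closed connected oriented $k$-manifold, we denote by $c:M\to S^k$ the map of degree one, which is unique up to homotopy.

**Theorem 4.1.** *For each $k\ge1$ there is a closed connected oriented stably parallelizable $k$-manifold $M_k$ with the following property. For every displaceable group $G$ and every $x\in\pi_k(BG^+)$, there is a homomorphism $\rho:\pi_1(M_k)\to G$ such that the composite*
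$$
M_k\xrightarrow{\ \rho\ }BG\longrightarrow BG^+
$$
*is homotopic to $x\circ c$. In particular, every spherical class in $H_k(G;\mathbb Z)$ has the form $\rho_*[M_k]$.*

*Proof.* By (1.1) and proposition 1.4, $x$ comes from a countable displaceable subgroup. So it suffices to treat countable groups. Let $(G_i,x_i)_{i\in I}$ be a set of representatives of the isomorphism classes of pairs $(G,x)$ with $G$ countable and displaceable. By theorem 3.1, there is a map $\xi:S^k\to BG_I^+$ with components $x_i$.

Let $E$ be the homotopy pull-back of $BG_I\to BG_I^+$ along $\xi$. The map $E\to S^k$ is acyclic, so it induces an isomorphism on framed bordism. Hence there is a closed stably framed manifold $M_k$ with a map to $E$ whose composite to $S^k$ has degree one. Since $E$ is connected, we can make $M_k$ connected by taking connected sums.

The composite $M_k\to E\to BG_I\to BG_i$ is induced, up to homotopy, by a homomorphism $\pi_1(M_k)\to G_i$. This homomorphism has the required property for $x_i$. ∎

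Let $N(k)$ be the number of $k$-simplices in a triangulation of $M_k$.

**Corollary 4.2.** *Let $G$ be displaceable. Every spherical class in $H_k(G;\mathbb Z)$ is represented by a sum of at most $N(k)$ simplices of $BG$ with signs $\pm1$. If $G$ is perfect, this holds for every class of degree $2$ or $3$.*

*Proof.* After ordering the vertices and choosing a maximal tree, a homomorphism $\rho$ gives a simplicial map $M_k\to BG$. This proves the first statement. If $G$ is perfect, then $BG^+$ is simply connected, and the Hurewicz map is onto in degrees $2$ and $3$. ∎

(4.2) For an integral chain $z$, let $|z|$ be the sum of the absolute values of its coefficients.

**Theorem 4.3.** *There is a function $F(k,n)$ with the following property. Let $k\ge 1$, and let $G$ be displaceable with $H_j(G;\mathbb Z)=0$ for $0<j<k$. If a $k$-cycle $z$ of $BG$ with $|z|\le n$ is a boundary, then $z=\partial y$ with $|y|\le F(k,n)$.*

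*Proof.* Otherwise there is a sequence of pairs $(G_i,z_i)$ as in the statement whose smallest fillings have sizes tending to infinity. Passing to a subsequence, we may write $z_i=\sum_{l=1}^r\varepsilon_l\sigma^l_i$, where neither $r$, nor the signs $\varepsilon_l$, nor the pattern of coincidences among the faces of the $\sigma_i^l$ depends on $i$. Then the $z_i$ are the components of a cycle $z$ of $B(\prod G_i)$.

Each $BG_i^+$ is $(k-1)$-connected with abelian fundamental group. Theorem 3.1 and the Hurewicz theorem give
$$
H_k\Big(\prod G_i;\mathbb Z\Big)\cong\prod H_k(G_i;\mathbb Z).
$$
So $z=\partial y$ for some $y$. The components of $y$ fill the $z_i$ and have size at most $|y|$, a contradiction. ∎

For a perfect displaceable group, theorem 4.3 applies with $k=2$. A homologically trivial flat bundle over a surface then bounds a chain whose size is controlled by the genus alone.

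## §5 Rational classes.

In this section we show that, with rational coefficients, the coproduct is the only obstruction to representing classes with few simplices.

(5.1) Let $G$ be displaceable. The diagonal makes $H=H_*(G;\mathbb Q)$ a connected graded cocommutative coalgebra.

**Definition 5.1.** Let $x\in H_k$, $k\ge1$. The *weight* $w(x)$ is the least number of simplices occurring in a rational cycle that represents $x$. The *rank* $\operatorname{rk}(x)$ is the least dimension of a graded subcoalgebra containing $x$.

**Theorem 5.2.** *There is a function $f(k,r)$ such that, for every displaceable $G$ and every $x\in H_k(G;\mathbb Q)$,*
$$
2^{-k-1}\operatorname{rk}(x)\le w(x)\le f(k,\operatorname{rk}(x)).
$$
*If $x$ is primitive, then $w(x)\le N(k)$.*

The first inequality holds in any group. A cycle with $w$ simplices lies in a subcomplex of $BG$ with at most $2^{k+1}w$ nondegenerate simplices, and the image of the homology of this subcomplex is a subcoalgebra. The other statements need two lemmas.

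(5.2) Let $\overline H$ be the part of positive degree, and let $\overline\Delta_l:\overline H\to\overline H^{\otimes l}$ be the iterated reduced coproduct, with $\overline\Delta_1=\mathrm{Id}$. Put
$$
F_l=\operatorname{Ker}\overline\Delta_{l+1}.
$$
Then $F_0=0$, the space $V=F_1$ consists of the primitive classes, and $H_k\subset F_k$.

The *symbol* of $x\in F_l$ is $\overline\Delta_lx$. By coassociativity and cocommutativity, it is a graded symmetric element of $V^{\otimes l}$. It vanishes exactly when $x\in F_{l-1}$. If $x$ lies in a subcoalgebra $C$, its symbol lies in $(V\cap C)^{\otimes l}$. Since the coefficients are rational, symmetric tensors are linear combinations of symmetrizations
$$
p_1\odot\dots\odot p_l=\sum_{\pi\in\mathfrak S_l}\pm\,p_{\pi(1)}\otimes\dots\otimes p_{\pi(l)},
$$
with the Koszul signs.

**Lemma 5.3.** *Let $p_1,\dots,p_l$ be homogeneous primitive classes whose degrees add up to $k$. There is a class $y\in F_l\cap H_k$ with symbol $p_1\odot\dots\odot p_l$ and with*
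$$
w(y)\le k!\,w(p_1)\cdots w(p_l).
$$

*Proof.* Represent each $p_j$ by a cycle with $w(p_j)$ simplices. For a large enough finitely generated $\Gamma\subset G$, these cycles define primitive classes $u_j\in H_*(\Gamma;\mathbb Q)$. Let $t$ displace $\Gamma$ $l$ times, and consider the homomorphism
$$
\mu:\Gamma^l\to G,\qquad \mu(\gamma_1,\dots,\gamma_l)=\prod_j t^j\gamma_jt^{-j}.
$$
Put $y=\mu_*(u_1\times\dots\times u_l)$. The Künneth isomorphism respects coproducts, and $\mu$ is conjugate to the inclusion on each factor. So $y$ lies in $F_l$ and has the stated symbol. The shuffle formula writes each product of simplices with at most $k!$ simplices, which gives the bound. ∎

**Lemma 5.4.** *The Hurewicz map $\pi_k(BG^+)\otimes\mathbb Q\to V_k$ is an isomorphism.*

*Proof.* Choose linear retractions $H_j\to V_j$. They define a map
$$
\varphi:BG^+\longrightarrow K=\prod_{j\ge1}K(V_j,j).
$$
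The Hurewicz map identifies $\pi_jK=V_j$ with the primitive part of $H_j(K;\mathbb Q)$. By construction, $\varphi_*$ is the identity on primitive classes.

It follows that $\varphi_*$ is injective on symbols. By lemma 5.3, it is also surjective on symbols. By induction on $l$, it is an isomorphism on each $F_l$. Thus $\varphi$ is a rational homology isomorphism. Both spaces are simple, by proposition 1.5, so $\varphi$ induces isomorphisms on rational homotopy groups ([B-K, Ch. V]). ∎

(5.3) *End of the proof of theorem 5.2.* By lemma 5.4, a primitive class is a rational multiple of a spherical one. So its weight is at most $N(k)$, by corollary 4.2.

Put $N=\max_{j\le k}N(j)$. We prove, by induction on $l\le k$, that the weight of a class $x\in F_l\cap H_k$ of rank at most $r$ is bounded in terms of $k$, $l$ and $r$. The case $l=0$ is trivial.

Let $C$ be a graded subcoalgebra of dimension at most $r$ containing $x$. Using a homogeneous basis of $V\cap C$, we write the symbol of $x$ as a combination of at most $r^l$ symmetrizations. Lemma 5.3 gives a class $y\in F_l\cap H_k$ with the same symbol and with
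$$
w(y)\le r^l\,k!\,N^l .
$$
Then $x-y\in F_{l-1}$. A sum of subcoalgebras is a subcoalgebra, so the first inequality of the theorem gives
$$
\operatorname{rk}(x-y)\le r+2^{k+1}r^l\,k!\,N^l .
$$
The induction hypothesis bounds $w(x-y)$, and $w(x)\le w(x-y)+w(y)$. ∎

**Remark 5.5.** The dependence on the rank cannot be removed. Let $G$ be the group of compactly supported $C^\infty$ diffeomorphisms of the line. It is perfect, and the Godbillon-Vey class maps $H_2(G;\mathbb Z)$ onto $\mathbb R$ ([Ma], [Th 1], [Th 2]). Hence $V_2$ has infinite dimension. For independent $p_1,\dots,p_{2m}\in V_2$, lemma 5.3 gives a class of degree four with symbol $\sum_j p_{2j-1}\odot p_{2j}$. Its rank is at least $2m$. So the weight is unbounded on $H_4(G;\mathbb Q)$, and the last statement of corollary 4.2 fails in degree four.

## §6 Foliations.

In this section we show that each homotopy group of Haefliger's classifying space is realized by foliations of a single manifold.

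(6.1) Let $\mathcal G$ be the identity component of the topological group of compactly supported $C^\infty$ diffeomorphisms of $\mathbb R^q$, and let $G$ be the underlying discrete group. The homotopy fibre $B\overline{\mathcal G}$ of $BG\to B\mathcal G$ classifies *foliated products*. These are the foliations of $M\times\mathbb R^q$ of codimension $q$ that are transverse to the fibres $\mathbb R^q$ and horizontal outside $M\times K$, for some compact $K$.

Let $F\Gamma_q$ be the classifying space of $C^\infty$ Haefliger structures of codimension $q$ with trivialized normal bundle. The theorem of Mather and Thurston ([Ma], [Th 2], see also [Me]) states that the classifying map
$$
B\overline{\mathcal G}\longrightarrow\Omega^qF\Gamma_q
$$
is an isomorphism on integral homology.

**Theorem 6.1.** *Let $k,q\ge1$ and $\xi\in\pi_{k+q}(F\Gamma_q)=\pi_k(\Omega^qF\Gamma_q)$. There is a foliated product on $M_k\times\mathbb R^q$ whose classifying map $M_k\to\Omega^qF\Gamma_q$ is homotopic to $\xi\circ c$.*

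*Proof.* Since $B\mathcal G$ is simply connected, the map $BG\to B\mathcal G$ factors through $BG^+$. Let $Y$ be the homotopy fibre of $BG^+\to B\mathcal G$. It is connected, and it is nilpotent because $BG^+$ is simple. The space $B\overline{\mathcal G}$ is the homotopy pull-back of
$$
BG\longrightarrow BG^+\longleftarrow Y.
$$
Hence $B\overline{\mathcal G}\to Y$ is acyclic.

The fundamental group of $\Omega^qF\Gamma_q$ is abelian, so the classifying map factors through a map $Y\to\Omega^qF\Gamma_q$. This is a homology isomorphism of nilpotent spaces, and therefore a weak equivalence.

We may now regard $\xi$ as an element of $\pi_k(Y)$. Theorem 4.1, applied to its image in $\pi_k(BG^+)$, gives a map $M_k\to BG$ that becomes homotopic to $\xi\circ c$ in $BG^+$. These two maps and the homotopy define the required map $M_k\to B\overline{\mathcal G}$. ∎

In particular, any system of values taken by the secondary characteristic classes on an element of $\pi_{k+q}(F\Gamma_q)$ is taken by a foliated product over $M_k$. The base depends neither on these values nor on the codimension.
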